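\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\M{\mathbb M}
\def\Y{\mathsf Y}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\C{\mathcal C}
\def\cL{\mathcal L}
\def\tO{\widetilde O}
\def\ngl{O(T^{-\infty})}

\title{Complete asymptotic expansion for the maximum\\ of a log-correlated Gaussian field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Madaule proved that the recentred maximum of a star scale invariant Gaussian field on $[0,1]^d$, cut off at scale $e^{-t}$, converges in law to a randomly shifted Gumbel variable. We show that its distribution function has a uniform asymptotic expansion to all orders in $t^{-1/2}$ and $\log t$. The first two corrections, of orders $t^{-1/2}$ and $t^{-1}\log t$, are translations that depend only on the dimension, and we compute them. In particular the rate of convergence in Madaule's theorem is exactly $t^{-1/2}$. The same results hold for the mollifications of every log-correlated Gaussian field whose covariance has a H\"older regular part, such as the planar Gaussian free field.
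\end{abstract}

\section{Introduction}

Log-correlated Gaussian fields underlie Kahane's theory of multiplicative chaos \cite{Kah}. Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV} conjectured that the maximum of a star scale invariant field converges, after recentring, to a Gumbel law shifted by the critical chaos. This was proved by Madaule \cite{Mad}. On the lattice, convergence was obtained for the planar free field by Bramson, Ding and Zeitouni \cite{BDZ}, for a general class of fields by Ding, Roy and Zeitouni \cite{DRZ}, and in random environments by Schweiger and Zeitouni \cite{SZ}. To our knowledge, no rate of convergence is known in any of these cases.

Much more is known for branching Brownian motion, because the law of its maximum solves the Fisher--KPP equation. Bramson's logarithmic delay \cite{Bra} is followed by a term $-3\sqrt{\pi/t}$, predicted by Ebert and van Saarloos \cite{EvS} and proved by Nolen, Roquejoffre and Ryzhik \cite{NRR}. Next comes a term $\frac98(5-6\log2)\frac{\log t}t$, found by Berestycki, Brunet and Derrida \cite{BBD1,BBD2} and proved by Graham \cite{Gra}. Graham's theorem has an error $O(t^{-3/2+\epsilon})$, and he derived the higher orders formally.

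In this paper we prove an expansion to all orders for Gaussian fields, where no closed equation is available for the law of the maximum. We borrow several ideas. The decomposition into independent blocks separated by buffer zones comes from \cite{Mad,BDZ}. The comparison of a front with a heat equation killed on a boundary comes from \cite{HNRR,NRR}. The constants are computed by the Laplace transform method of \cite{BBD2}. The reduction of general fields to star scale invariant ones is in the spirit of \cite{JSW}. The new ingredient is an iteration that gains a fixed power of $t$ at each step and needs no approximate solution.

\subsection{The fields and the main result}

Let $d\ge1$, $\gamma=\sqrt{2d}$ and $|x|=\max_i|x_i|$. We consider two settings.

\medskip\noindent{\bf (A) Star scale invariant fields.} Let $k$ be a H\"older continuous stationary covariance function on $\R^d$, with $k(0)=1$ and $k(x)=0$ for $|x|\ge1$. Let $X$ be the continuous centred Gaussian process with
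\[
\E[X_s(x)X_t(y)]=\int_0^{s\wedge t}k(e^u(x-y))\,du .
\]
We set $Y_t=X_t-\gamma t$ and $\M_t=\max_{[0,1]^d}Y_t$.

\medskip\noindent{\bf (B) Mollified fields.} Let $\mathcal X$ be a centred Gaussian random distribution on a neighbourhood of $[0,1]^d$, with covariance $-\log\|x-y\|_2+\mathtt g(x,y)$, where $\mathtt g$ is H\"older continuous. Let $\theta$ be a Lipschitz probability density supported in $\{|x|\le1\}$, and $\theta_t=e^{dt}\theta(e^t\cdot)$. We set $\M_t=\max_{[0,1]^d}\theta_t*\mathcal X-\gamma t$.

\medskip Put $a_t=-\frac3{2\gamma}\log t$.

\medskip\noindent{\bf Theorem A (\cite{Mad}).} {\it In setting (A) with $k$ of class $C^1$, there is $C^*>0$ such that $\P(\M_t\le a_t+z)\to\E\exp(-C^*e^{-\gamma z}M')$ for all $z$. Here $M'$ is the limit of the derivative martingale on $[0,1]^d$.}

\medskip We refine the centring to
\begin{equation}\label{mt}
m_t=\frac1{\sqrt{2d}}\Big(-\frac32\log t-3\sqrt{\frac{\pi}{d\,t}}+\frac98(5-6\log2)\frac{\log t}{d\,t}\Big).
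\end{equation}

\begin{theorem}\label{main}
In both settings there are a random variable $Z\in(0,\infty)$ and bounded functions $G$ and $G_{j,b}$ ($j\ge3$, $b\ge0$), with only finitely many $G_{j,b}$ nonzero for each $j$, such that the following holds. With $F(z)=\E\exp(-e^{-\gamma z}Z)$, for every $n\ge2$,
\[
\sup_{z\in\R}\Big|\P(\M_t\le m_t+z)-F(z)-\frac{G(z)}t-\sum_{j=3}^n\sum_b G_{j,b}(z)\frac{(\log t)^b}{t^{j/2}}\Big|=o(t^{-n/2}).
\]
Moreover $\E\M_t-m_t$ has an expansion of the same form, with constant coefficients.
\end{theorem}

In the situation of Theorem A, $Z$ has the law of $C^*M'$. Since $F'$ and $F''$ are bounded, we obtain the exact rate in that theorem.

\begin{corollary}
Uniformly in $z$,
\[
\P(\M_t\le a_t+z)=F(z)+\frac{3\sqrt\pi}{\sqrt2\,d\,\sqrt t}\,F'(z)+O\Big(\frac{\log t}t\Big).
\]
\end{corollary}

\paragraph{Remark:} Setting (B) includes fields that are not translation invariant, an extension suggested in \cite{Mad}. The proof does not use Theorem A. Apart from classical Gaussian estimates, it uses the tail bounds of \cite{DRZ} and the inequalities of \cite{CCK}. We do not determine how many powers of $\log t$ occur at the orders $j\ge3$, and we do not treat lattice fields.

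\subsection{Strategy of proof}

Fix $k$ as in (A), with H\"older exponent $\alpha\le1$, and let $\beta=\alpha/3$. We treat two cut-offs at once. For the \emph{sharp} one, $\Y_t=Y_t$ and $\theta_t*f$ stands for $f$. For the \emph{smooth} one, $\Y_t=\theta_t*X_\infty-\gamma t$, where $X_\infty$ is the limit of $X_s$ as a distribution.

Cubes are closed and parallel to the axes, and $Q^+$ is the set of points within distance $1$ of $Q$. A \emph{profile} $f$ is a cube $Q_f$ of side at least $1$ together with a continuous function on $Q_f^+$. We define
\[
q_t(f)=\P\Big(\max_{Q_f}(\Y_t+\theta_t*f)>0\Big),\qquad W(f)=\int_{Q_f}e^{\gamma f},\qquad D(f)=-\max_{Q_f}f,
\]
and $u_t(z)=\P(\max_{[0,1]^d}\Y_t>z)$. We call $W(f)$ the weight and $D(f)$ the depth of $f$.

Let $T$ be large, $\ell=(\log T)^2$ and $L=\ell^2$. Let $\C_T$ be the set of profiles such that $Q_f$ has side at most $e^\ell$ and, for $x,y\in Q_f^+$,
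\begin{equation}\label{reg}
|f(x)-f(y)|\le L,\qquad |f(x)-f(y)|\le\ell|x-y|^\beta\ \text{ if }|x-y|\le1 .
\end{equation}

Let $\A$ be the linear span of the monomials $t^{-j/2}(\log t)^b$ with $j\in\mathbb Z$ and $b\in\mathbb Z_{\ge0}$. Let $\A'$ be the span of $1$, $t^{-1}$ and the monomials with $j\ge3$. Both are algebras. For $\B\in\{\A,\A'\}$, let $\B_J$ be the span of the monomials of $\B$ with $|j|,b\le J$. For a function $\varphi$ of $t$, depending on $T$ and on other parameters, we write
\[
\varphi\in\B+O(\eta)
\]
if $|\varphi-P|\le C\eta$ on $[T,4T]$ for some $P\in\B_J$, with $C$ and $J$ independent of $T$ and of the parameters. The coefficients of $P$ may depend on them in any way. A \emph{centring} is a function $\mu_t$ equal to $a_t$ plus a finite combination of monomials with $j\ge1$.

\begin{Proposition}\label{key}
Let $\mu$ be a centring. For both cut-offs the following hold, uniformly in $f\in\C_T$, $0\le h\le T^{1/4}$ and $t\in[T,4T]$.

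(i) For every $N$, $q_{t-h}(f-\mu_t)\in\A+O(T^{-N})$.

(ii) $q_{t-h}(f-m_t)\in\A'+O(T^{-3/2})$.

(iii) For every $N$, $q_{t-h}(f-\mu_t)$ is $O(T^{-N})$ if $D(f)\ge L$, and $1-O(T^{-N})$ if $D(f)\le-L$.

(iv) If $D(f)\le2L$ and $W(f)\le\ell$, there is a random variable $Z(f)\ge0$, not depending on $t$ or $h$, such that $1-q_{t-h}(f-z-\mu_t)=\E\exp(-e^{-\gamma z}Z(f))+o(1)$ for each fixed $z$.
\end{Proposition}

The proof has four steps.

\noindent{\bf Step 1:} For deep profiles, $q_t(f)$ is the integral of $u_t(-f)$. Hence $v_t(z)=e^{\gamma z}u_t(z)$ solves the heat equation with a source concentrated on $|z|\le L$.

\noindent{\bf Step 2:} An expansion of the source yields one of $v_t$ up to height $T^{1/4}$. The error keeps the same size, although $v_t$ grows linearly with the height.

\noindent{\bf Step 3:} We run the field for a time $\tau$ and cut it into independent blocks. The errors of the blocks add up in proportion to the critical additive martingale, which has size $\tau^{-1/2}$. This gains a power of $T$, and we return to Step 2.

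\noindent{\bf Step 4:} The same iteration in $\A'$ shows that the first corrections are translations. An exact identity for the source then gives their values.

\medskip Section 2 contains preliminaries, and Section 3 deduces Theorem \ref{main} from Proposition \ref{key}. Section 4 collects bounds on the maximum. Step 1 is carried out in Section 5, Steps 2 and 3 in Section 6, and Step 4 in Section 7. Two lemmas on expansions are proved in the Appendix.

\section{Preliminaries}

\paragraph{Convention:} The constants $c,C>0$ may change from line to line. They do not depend on $T$, $t$, $h$ or the profile. We write $\tO(x)$ for $O(x(\log T)^C)$, with $T=t$ in statements about $t\to\infty$. A quantity is \emph{negligible}, written $\ngl$, if it is $O(T^{-N})$ for every $N$; an example is $e^{-c\ell}$.

\medskip Let $\xi_s=Y_s(e^{-s}\cdot)$. By independence of the increments of $X$ and scaling,
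\begin{equation}\label{scal}
\Y_{t+s}(e^{-s}\cdot)=\theta_t*\xi_s+\Y'_t,
\end{equation}
where $\Y'_t$ is a copy of $\Y_t$ independent of $\xi_s$. Let $f_s$ be the profile $f(e^{-s}\cdot)+\xi_s$ on $e^sQ_f$. Then
\begin{equation}\label{markov}
q_{t+s}(f)=\E\,q_t(f_s),\qquad \E\, W(f_s)=W(f).
\end{equation}
For $t\ge1$, the restrictions of $\Y_t$ to sets at mutual distance at least $2$ are independent.

\begin{Lemma}\label{gauss}
Let $\xi$ be $\xi_s$ or $\Y_s(e^{-s}\cdot)$, let $0\le r\le2\gamma$, and let $\P^{x,r}$ have density proportional to $e^{r\xi(x)}$.

(i) Let $B\ni x$ be a cube of side at most $e^\ell+2$. With $\P^{x,r}$-probability at least $1-Ce^{-c\ell^2}$, $\xi$ is \emph{regular} on $B$, meaning that $2\xi$ satisfies \eqref{reg} there.

(ii) Let $S\ni x$ be a cube of side at most $3$. For every event $I$,
\[
\E\big[e^{r\max_S\xi}\mathbf 1_I\big]\le Ce^{(r^2/2-r\gamma)s}\,\P^{x,r}(I)^{1/2}.
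\]
\end{Lemma}

\begin{proof}
The field $\xi$ is stationary with mean $-\gamma s$. Its covariance $K$ satisfies
\begin{equation}\label{cov}
|K(x)-K(y)|\le C|x-y|^\alpha,\qquad K(x)=(s-\log_+|x|)_++O(1).
\end{equation}
For $\xi_s$ this follows from $K(x)=\int_0^sk(e^{-u}x)du$. For the smooth cut-off one adds the integrable, compactly supported function $\int_0^\infty k(e^u\cdot)du$ and convolves with $\theta*\theta(-\cdot)$, which preserves \eqref{cov}.

Under $\P^{x,r}$ the field keeps its covariance and gains the mean $rK(\cdot-x)$. By Kolmogorov's criterion and Gaussian concentration, its $\beta$-H\"older seminorm on a cube of side $3$ has Gaussian tails, uniformly in all parameters. Cauchy--Schwarz under $\P^{x,r}$ gives (ii). For $y\in B$, $\xi(y)-\xi(x)$ has mean and variance $O(\ell)$. A union bound over $O(e^{d\ell})$ cubes gives (i).
\end{proof}

Let $S$ be a cube of side $\epsilon\in[e^{-t},1]$. Cover it by cubes of side $e^{-t}$ and apply (ii) with $r=\gamma$ and $r=\gamma+1$. This gives
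\begin{equation}\label{first}
\P(\max\nolimits_S\Y_t>z)\le C\epsilon^de^{-\gamma z}\min(1,e^{t/2-z}).
\end{equation}
A profile $f\in\C_T$ varies by at most $1$ on cubes of side $\ell^{-1/\beta}$, and $|\theta_t*f-f|\le\ell e^{-\beta t}$ on $Q_f$. So, if $S$ runs over a partition of $Q_f$ into equal cubes of side in $[\frac12,1]$,
\begin{equation}\label{weight}
W(f)\le\sum_Se^{\gamma\max_Sf}=\tO(W(f)),\qquad q_t(f)=\tO(W(f))\quad(t\ge T/4).
\end{equation}
For the sharp cut-off the last bound holds for all $t\ge0$.

We turn to expansions. Each $\B_J$ has finite dimension and is invariant under dilations of $t$. Therefore interpolation at suitable fixed multiples of $T$ gives an approximant that is linear in $\varphi$ and optimal up to a constant factor. In particular, relations $\varphi\in\B+O(\eta)$ may be integrated over parameters, and they make sense for $\varphi$ with values in a Banach space.

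The algebra $\A$ is stable under differentiation. By Taylor's formula, if $P\in\A_J$ is $O(T^C)$ on $[T,4T]$, then
\begin{equation}\label{shift}
P(t-h)\in\A+O(T^{-N})\quad\text{for every $N$, uniformly in }|h|\le CT^{3/4}.
\end{equation}
Also, $e^{\pm\gamma\mu_t}$ has an expansion in $\A$ to all orders. The next lemma, an argument of Campanato type, turns local approximations into a global one.

\begin{Lemma}\label{glue}
Let $\varphi$ take values in a Banach space. Suppose that for every $T\ge T_0\ge2$ it is within $T^{-N}(\log T)^K$, on $[T,4T]$, of an element of $\B_J$ with coefficients in that space. Then there is one such element $P$ with $\|\varphi(t)-P(t)\|\le Ct^{-N}(\log t)^C$ for all $t\ge T_0$. The constant $C$ depends only on $J$, $N$ and $K$.
\end{Lemma}

\section{Proof of Theorem \ref{main} assuming Proposition \ref{key}}

\begin{Lemma}\label{reduce}
For each large $T$ there are $h\le\ell$ and a random profile $f$ with the following properties. We have $\E W(f)\le C$. Outside an event of negligible probability, $f\in\C_T$ and $|f|\le2L$. Finally, uniformly in $t\in[T,4T]$ and $z\in\R$,
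\[
\P(\M_t>z)=\E\,q_{t-h}(f-z)+\ngl .
\]
\end{Lemma}

\begin{proof}
In setting (A), take the sharp cut-off, $h=0$ and $f=0$ on $[0,1]^d$.

In setting (B), take the smooth cut-off and any smooth radial kernel $k$ as in (A). Put $K_{a,b}=\int_a^bk(e^u\cdot)du$. Then $K_{0,\infty}+\log\|\cdot\|_2$ is locally Lipschitz, so $\mathcal X$ has covariance $K_{0,\infty}(x-y)+\tilde{\mathtt g}(x,y)$ with $\tilde{\mathtt g}$ H\"older. Let $\eta=\theta_{\ell/2}$ and $\Phi=\eta*\mathcal X+\Phi'$. Here $\Phi'$ is an independent stationary Gaussian field with spectral density $(1-|\hat\eta|^2)\hat K_{0,\ell}\ge0$.

The covariance of $\Phi$ is $K_{0,\ell}$ plus the convolution of $\tilde{\mathtt g}+K_{\ell,\infty}$ with $\eta$ in both variables. We have $\|K_{\ell,\infty}\|_1\|\eta\|_\infty\le Ce^{-d\ell/2}$, so this covariance equals $K_{0,\ell}+\tilde{\mathtt g}+O(e^{-c\ell})$. Taking $X$ independent of $\Phi$, we see that the covariances of
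\[
\theta_t*\mathcal X\qquad\text{and}\qquad\theta_t*(\Phi+X_\infty-X_\ell)
\]
differ by $O(e^{-c\ell})$, uniformly on $[0,1]^d$.

We use Theorem 2 and Corollary 1 of \cite{CCK}. Consider two centred Gaussian vectors in $\R^p$ with variances in $[\frac12,2]$, whose covariances differ by at most $\Delta$. The distribution functions of their maxima then differ by at most $C\Delta^{1/3}(1\vee\log(p/\Delta))^{2/3}$. Moreover each maximum lies in a given interval of length $\epsilon$ with probability at most $C\epsilon(1\vee\log(p/\epsilon))^{1/2}$.

Our two fields have variances $t+O(1)$, and their increments have variance at most $Cte^{2t}|x-y|^2$. Restricting to a grid of mesh $e^{-3t}$ therefore changes their maxima by at most $e^{-t}$, outside an event of negligible probability. Apply the two inequalities on this grid, after dividing by $\sqrt t$. As $\log p=O(T)$, the distribution functions of the two maxima differ by a negligible amount.

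By scaling, the last assertion follows with $h=\ell$ and $f=\Phi(e^{-\ell}\cdot)-\gamma\ell$ on $[0,e^\ell]^d$. This field has variance $\ell+O(1)$, which gives $\E W(f)\le C$. Its increments have variance at most $C|x-y|^2$, and the other assertion follows as in Lemma \ref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The class $\C_T$ is stable under addition of constants, and the law of $f$ does not depend on $t\in[T,4T]$. We can therefore average Proposition \ref{key}(i) and (ii) over $f$. Uniformly in $z$, the function $t\mapsto\P(\M_t\le m_t+z)$ lies in $\A+O(T^{-N})$ for every $N$, and in $\A'+O(T^{-3/2})$. Apply Lemma \ref{glue} in the space of bounded measurable functions of $z$. The first fact gives an expansion to all orders. The second shows that its only terms with $j\le2$ are $F$ and $G/t$.

Being a uniform limit of distribution functions, $F$ is a distribution function. Since $\P(W(f)>\ell)\to0$, part (iv) gives variables $Z_T\ge0$ with $\E\exp(-e^{-\gamma z}Z_T)\to F(z)$ for all $z$. By the continuity theorem for Laplace transforms, $F$ has the stated form, with $0<Z<\infty$ almost surely.

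By (iii), $\P(|\M_t-m_t|>3L)$ is negligible. Also $\E\M_t^2=O(t^2)$, by the standard bounds for Gaussian maxima. By Cauchy--Schwarz,
\[
\E\M_t-m_t=\int_{-3L}^{3L}\big(\mathbf 1_{z>0}-\P(\M_t\le m_t+z)\big)dz+\ngl ,
\]
and Lemma \ref{glue} applies again.
\end{proof}

\section{Bounds on the maximum}

We use Proposition 1.1 and Lemma 2.2 of \cite{DRZ}, in the following special case. Let $\chi$ be a centred Gaussian field on $\{0,\dots,n-1\}^d$ with constant variance and $|\E\chi_x\chi_y-\log n+\log_+|x-y||\le C_0$. Then
\[
\P\Big(\max\chi>\gamma\log n-\tfrac3{2\gamma}\log\log n+y\Big)
\]
is at most $Cye^{-\gamma y}$ for $y\ge1$, and at least $cye^{-\gamma y}$ for $1\le y\le\sqrt{\log n}$. The constants depend only on $d$ and $C_0$.

\begin{Lemma}\label{tails}
Let $T/4\le t\le4T$. Then $u_t(a_T+y)\le\tO(1+y_+)e^{-\gamma y}$ for all $y$, and $u_t(a_T+y)\ge c(1+y_+)e^{-\gamma y_+}$ for $y\le T^{1/3}$.
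\end{Lemma}

\begin{proof}
By \eqref{cov}, the quoted bounds apply to $\xi+\gamma t$, where $\xi=\Y_t(e^{-t}\cdot)$, with $n=\lfloor e^t\rfloor$. This gives the lower bound.

For the upper bound, cover $[0,e^t]^d$ by unit cubes. By Lemma \ref{gauss}, the cubes on which $\xi$ is not regular contribute $\ngl e^{-\gamma y}$. On the others, the maximum is within $1$ of the maximum over a grid of mesh about $\ell^{-1/\beta}$. This grid is covered by $\tO(1)$ translates of $\{0,\dots,n-1\}^d$.
\end{proof}

\begin{Lemma}\label{heavy}
Let $T/2\le t\le4T$ and $z=a_T+O(1)$. Let $g_1,\dots,g_n\in\C_T$ have depth at most $T^{1/4}$ and total weight at least $T^{1/32}$. Then $\prod_i(1-q_t(g_i-z))$ is negligible.
\end{Lemma}

\begin{proof}
Partition each $Q_{g_i}$ into cubes $S$ as in \eqref{weight}, and put $y_S=-\max_Sg_i$. Each $S$ contains a cube $S'$ of side $\frac12\ell^{-1/\beta}$ on which $\theta_t*g_i\ge-y_S-2$. Let $b=\frac1{64\gamma}\log T$.

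Suppose first that $y_S\ge-b$ for all $S$. Then $\sum_Se^{-\gamma(y_S)_+}\ge T^{1/64}$. The unit cube is covered by $\tO(1)$ translates of $S'$, so Lemma \ref{tails} gives
\[
\P(\max\nolimits_{S'}\Y_t>z+y_S+2)\ge c\ell^{-C}e^{-\gamma(y_S)_+}.
\]
For each $i$ these events fall into $5^d$ classes of independent events. Keeping the best class for each $i$, we bound the product by $\exp(-c\ell^{-C}T^{1/64})$.

Suppose now that $y_S<-b$ for some $S$. It suffices to show that $\P(\max_{S'}\Y_t\le a_T-b/2)$ is negligible. Use \eqref{scal} with $s=\sqrt{\log T}$. We have $\xi_s\ge-b/2$ on $(e^sS')^+$ outside an event of probability $Ce^{ds-cb^2/s}$, which is negligible. The cube $e^sS'$ contains $e^{s/2}$ unit cubes at mutual distance at least $2$. On each of them, independently, $\Y'_{t-s}$ exceeds $a_T$ with probability at least $c$. Finally $(1-c)^{e^{s/2}}$ is negligible.
\end{proof}

Proposition \ref{key}(iii) follows from \eqref{weight} and Lemma \ref{heavy}.

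Let $\tau$ be $\lfloor T^{1/4}\rfloor$ or $\lfloor T^{1/16}\rfloor$, and let $f\in\C_T$. Partition $e^\tau Q_f$ into equal cubes $B^+$ of side in $[e^\ell/2,e^\ell]$. The smaller cubes $B$, which we call \emph{blocks}, are at mutual distance at least $2$. Let $g_B$ be the profile $f_\tau$ on $B$. A block is \emph{good} if $g_B\in\C_T$ and $D(g_B)\le\tau$.

\begin{Lemma}\label{blocks}
Let $f\in\C_T$ with $D(f)\le\tau/2$. For $T/2\le t\le4T$ and $z=a_T+O(1)$,
\begin{gather}
1-q_t(f-z)=\E\prod_{B\ \rm good}\big(1-q_{t-\tau}(g_B-z)\big)+\ngl W(f),\label{prod}\\
\E\min(W(f_\tau),T)=\tO\big(\tau^{-1/2}(1+D(f)_+)W(f)\big).\label{gain}
\end{gather}
\end{Lemma}

\begin{proof}
Given $\xi_\tau$, the blocks are independent. So the error in \eqref{prod} is at most the probability of an exceedance outside the good blocks. By \eqref{first}, this is at most
\[
CT^{3/2}\,\E\sum_Se^{\gamma\max_{S^+}f_\tau},
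\]
where $S$ runs over unit cubes covering the sets $B^+\setminus B$ and the bad blocks.

The function $f(e^{-\tau}\cdot)$ varies by at most $1$ on each $(B^+)^+$. By Lemma \ref{gauss}(ii), the sum over all unit cubes therefore has mean $O(W(f))$, and the sets $B^+\setminus B$ account for a fraction $O(e^{-\ell})$ of this bound. If $B$ is bad and $x\in B$, then either $\xi_\tau$ is not regular on $B^+$ or $\xi_\tau(x)\le-\tau/3$. Under $\P^{x,\gamma}$ the variable $\xi_\tau(x)$ is centred with variance $\tau$, so both events have negligible probability. Lemma \ref{gauss}(ii) now gives \eqref{prod}.

Let $I$ be the event that $f+Y_n\le\ell$ on $Q_f$ for $n=0,\dots,\tau$. By \eqref{weight} for the sharp cut-off, $\P(I^c)=\ngl W(f)$. Let $\mathsf B$ be a standard Brownian motion. Girsanov's theorem gives
\[
\E[W(f_\tau)\mathbf 1_I]\le\int_{Q_f}e^{\gamma f(x)}\,\P\Big(\max_{n\le\tau}\mathsf B_n\le\ell-f(x)\Big)dx .
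\]
The ballot estimate $\P(\max_{n\le\tau}\mathsf B_n\le y)\le C(1+y_+)\tau^{-1/2}$ yields \eqref{gain}.
\end{proof}

\section{The tail of the maximum}

\subsection{Linearization}

\begin{Lemma}\label{linear}
Let $T/4\le t\le4T$ and $f\in\C_T$ with $D(f)\ge L/2$. Then
\[
q_t(f)=\int_{Q_f}u_t(-f(x))\,dx+\ngl W(f).
\]
\end{Lemma}

\begin{proof}
Let $\epsilon=e^{-\ell}$, and let $\mathcal E$ be the set of points of $Q_f$ where $\Y_t+\theta_t*f>0$. Put $s=2\ell+2$. If $\operatorname{diam}\mathcal E>\epsilon^2$, then $e^s\mathcal E$ meets two cubes at distance at least $2$ in a fixed covering by unit cubes. Condition on $\xi_s$, and use independence, \eqref{first}, and Lemma \ref{gauss}(ii) with $r=2\gamma$. We get
\[
\P(\operatorname{diam}\mathcal E>\epsilon^2)\le e^{C\ell}e^{-2\gamma D(f)}\le e^{-cL}W(f).
\]

Let $S_x=x+[-\frac\epsilon2,\frac\epsilon2]^d$ and $\mathcal N=\epsilon^{-d}\operatorname{Leb}\{x:S_x\cap\mathcal E\ne\emptyset\}$. We always have $\mathcal N\le e^{C\ell}$. If $\mathcal E$ is nonempty with diameter at most $\epsilon^2$, then $1\le\mathcal N\le(1+\epsilon)^d$. Hence
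\begin{equation}\label{vol}
q_t(f)=\E\mathcal N+\ngl W(f)=\epsilon^{-d}\int\P(S_x\cap\mathcal E\neq\emptyset)\,dx+\ngl W(f).
\end{equation}
By \eqref{first} and \eqref{weight}, the points $x$ within distance $\epsilon$ of $\partial Q_f$ contribute $\tO(\epsilon W(f))$. Put $u^\epsilon(z)=\P(\max_{S_0}\Y_t>z)$ and $\epsilon'=2\ell\epsilon^\beta$. For the other points of $Q_f$, the integrand lies between the two values $u^\epsilon(-f(x)\pm\epsilon')$.

The maximum of a centred Gaussian vector with unit variances has a density equal to the standard normal density times a nondecreasing function; see the proof of Theorem 3 in \cite{CCK}. Thus its tail divided by the normal tail is nondecreasing. This property passes to maxima of continuous fields. Since $\Y_t$ has mean $-\gamma t$ and constant variance $t+O(1)$, it gives
\[
u^\epsilon(z-\epsilon')\le(1+C\epsilon')\,u^\epsilon(z+\epsilon')\qquad(0\le z\le t).
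\]
Together with \eqref{first}, which also handles $z>t$, this shows that
\[
u^\epsilon(z-\epsilon')-u^\epsilon(z+\epsilon')=\ngl\,\epsilon^de^{-\gamma z}\qquad(z\ge0).
\]
So \eqref{vol} becomes $q_t(f)=\epsilon^{-d}\int_{Q_f}u^\epsilon(-f)+\ngl W(f)$. Apply this to the constant profile $-z$ on $[0,1]^d$. We obtain $\epsilon^{-d}u^\epsilon(z)=u_t(z)+\ngl e^{-\gamma z}$ for $z\ge L/2$, and the lemma follows.
\end{proof}

\subsection{The heat equation}

Let $p_r$ be the centred normal density of variance $r$. Put $v_t(z)=e^{\gamma z}u_t(z)$ for $t\ge0$, and $v_t=0$ for $t<0$. By \eqref{first},
\begin{equation}\label{vbound}
0\le v_t(z)\le C\min(e^{\gamma z},1,e^{t/2-z}).
\end{equation}
We define the \emph{source} $\sigma_t$ and a smoothed version $w_t$ of $v_t$ by
\begin{equation}\label{duh}
\sigma_t=v_t-p_1*v_{t-1},\qquad w_t=\int_1^2p_r*v_{t-r}\,dr=\int_0^{t-1}p_{t-s}*\sigma_s\,ds .
\end{equation}
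The last equality follows by telescoping. Let $E_K=L^1(\R,(1+|z|)^Kdz)$.

\begin{Lemma}\label{heat}
Let $T/2\le t\le4T$. Then $v_t(z)-w_t(z)$ is negligible uniformly in $z\ge L$, and $w_t(z)$ is negligible uniformly in $z\le-L$. For every $K$, $\sigma_t\mathbf 1_{|z|\ge L}$ is negligible in $E_K$, and $\|\sigma_t\|_{E_K}=\tO(T^{-3/2})$.
\end{Lemma}

\begin{proof}
Let $z\ge L$ and $r\in[1,2]$. By \eqref{markov}, $u_t(z)=\E q_{t-r}(\xi_r-z)$, where the profile has cube $Q=[0,e^r]^d$. Outside an event of negligible probability, $\xi_r$ is regular and at most $L/2$ on $Q^+$, and Lemma \ref{linear} applies. By \eqref{first} and Cauchy--Schwarz, the exceptional event contributes $\ngl e^{-\gamma z}$ to the expectation of each side of that lemma. Thus
\[
u_t(z)=e^{dr}\,\E\, u_{t-r}(z-Y_r(0))+\ngl e^{-\gamma z}.
\]
By Girsanov's theorem this says that $v_t(z)=p_r*v_{t-r}(z)+\ngl$. Together with \eqref{vbound}, this gives all the assertions except the last. For that one, use $v_t(z)\le\tO(T^{-3/2})(1+|z|)$, which follows from Lemma \ref{tails}.
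\end{proof}

Let $H_r(y,x)=p_r(y-x)-p_r(y+x)$. Suppose that $z_0+y\ge L$ and $z_0-y\le-L$. Subtracting $w_t(z_0-y)$ from $w_t(z_0+y)$, we obtain for $T/2\le t\le4T$
\begin{equation}\label{refl}
v_t(z_0+y)=\int_0^{t-1}\!\!\int\sigma_s(z_0+x)H_{t-s}(y,x)\,dx\,ds+\ngl .
\end{equation}
For $y>0$ we have $|H_r(y,x)|\le C|x|yr^{-3/2}$, with an extra factor $e^{-y^2/(8r)}$ when $|x|\le y/2$. Hence
\begin{equation}\label{kernel}
\int_1^\infty\sup_x\frac{|H_r(y,x)|}{1+x^2}\,dr\le C\int_1^\infty(ye^{-y^2/(8r)}+1)r^{-3/2}dr\le C .
\end{equation}
It is essential that this bound does not grow with $y$.

\subsection{The leading order}

From now on $\mu$ is a centring and $t\in[T,4T]$. Statements involving $h$ are uniform in $0\le h\le CT^{1/4}$, for every fixed $C$. We put
\[
V_h(t,y)=e^{\gamma y}u_{t-h}(\mu_t+y)=e^{-\gamma\mu_t}v_{t-h}(\mu_t+y).
\]
For $g\in\C_T$ with $D(g)\ge2L$, Lemma \ref{linear} reads
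\begin{equation}\label{deep}
q_{t-h}(g-\mu_t)=\int_{Q_g}e^{\gamma g(x)}V_h(t,-g(x))\,dx+\ngl W(g).
\end{equation}

\begin{Lemma}\label{lead}
For $f\in\C_T$ with $D(f)\le T^{1/16}$,
\begin{equation}\label{const}
q_{t-h}(f-\mu_t)=q_T(f-a_T)+\tO(T^{-1/16}W(f)).
\end{equation}
Moreover Proposition \ref{key}(iv) holds.
\end{Lemma}

\begin{proof}
Let $2L\le y\le CT^{1/4}$, $z=\mu_t+y$ and $t'=t-h$. Apply \eqref{refl} at time $t'$ with $z_0=0$. By \eqref{kernel}, the times $s\ge t'/2$ contribute $\tO(T^{-3/2})$. For $s\le t'/2$,
\[
H_{t'-s}(z,x)=\sqrt{2/\pi}\,zx\,(t')^{-3/2}\big(1+O((s+z^2+x^2)/T)\big).
\]
We know that $\|\sigma_s\|_{E_3}=\tO(s^{-3/2})$ as $s\to\infty$. Therefore
\[
V_h(t,y)=Ay+\tO(1),\qquad A=\sqrt{2/\pi}\int_0^\infty\!\!\int x\sigma_s(x)\,dx\,ds ,
\]
and $A>0$ by Lemma \ref{tails}. It follows that, for $g\in\C_T$ with $D(g)\le 2T^{1/4}$,
\begin{equation}\label{box}
q_{t-h}(g-\mu_t)=A\int_{Q_g}(-g)_+e^{\gamma g}+\tO(W(g)).
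\end{equation}
Indeed, this follows from \eqref{deep} if $D(g)\ge2L$. Otherwise both the left side and the integral are $\tO(W(g))$, by Lemma \ref{tails} and \eqref{weight}.

Apply \eqref{prod} with $\tau=\lfloor T^{1/4}\rfloor$ to both probabilities in \eqref{const}. By \eqref{box}, the two products differ by $\tO(\min(W(f_\tau),1))$. Now \eqref{gain} gives \eqref{const}.

For (iv), let $Z(f)=A\sum_{B\ \rm good}\int_B(-g_B)_+e^{\gamma g_B}$ and $q_B=q_{t-h-\tau}(g_B-z-\mu_t)$. By \eqref{gain}, $W(f_\tau)\le T^{-1/16}$ with probability $1-o(1)$. On this event, \eqref{box} gives $\sum q_B=e^{-\gamma z}Z(f)+o(1)$. Also $\max q_B=o(1)$, since $q_B$ is negligible if $D(g_B)\ge2L$ and is $\tO(W(g_B))$ otherwise. Hence the product in \eqref{prod} equals $\exp(-e^{-\gamma z}Z(f))+o(1)$.
\end{proof}

\section{Proof of Proposition \ref{key}(i)}

For a fixed centring we consider two properties, one near the front and one far above it.
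\begin{align*}
\mathbf N(\B,N):&\quad q_{t-h}(f-\mu_t)\in\B+\tO(T^{-N}W(f))&&\text{for }f\in\C_T\text{ with }D(f)\le3L;\\
\mathbf F(\B,N):&\quad V_h(t,y)\in\B+\tO(T^{-N})&&\text{for }2L\le y\le CT^{1/4},\text{ for every }C.
\end{align*}
By \eqref{const}, $\mathbf N(\B,\frac1{16})$ holds for both algebras.

\begin{Lemma}\label{inner}
Let $N\ge\frac1{16}$. Then $\mathbf N(\B,N)$ and $\mathbf F(\B,N)$ imply $\mathbf N(\B,N+\frac1{32})$.
\end{Lemma}

\begin{proof}
Let $D(f)\le3L$, and apply \eqref{prod} with $\tau=\lfloor T^{1/16}\rfloor$. For each good block put
\[
q_B(t)=q_{t-h-\tau}(g_B-\mu_t),\qquad\Delta_B(t)=q_B(t)-q_B(T).
\]
Let $\mathcal W$ be the total weight of the good blocks. It does not depend on $t$, and $\mathcal W\le W(f_\tau)$.

By \eqref{const}, $|\Delta_B|\le\varepsilon W(g_B)$ with $\varepsilon=\tO(T^{-1/16})$. We also have $|\Delta_B-P_B|\le\eta W(g_B)$ for some $P_B\in\B_J$, with $\eta=\tO(T^{-N})$. This follows from $\mathbf N(\B,N)$ if $D(g_B)\le3L$, and from $\mathbf F(\B,N)$ and \eqref{deep} otherwise. Enlarging $\varepsilon$, we may assume that $|P_B|\le\varepsilon W(g_B)$ too.

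If $\mathcal W\ge T^{1/32}$, then $\prod(1-q_B)$ is negligible by Lemma \ref{heavy}. Otherwise $\varepsilon\mathcal W=\tO(T^{-1/32})$, and we expand
\[
\prod_B(1-q_B(t))=\sum_I\ \prod_{B\notin I}(1-q_B(T))\prod_{B\in I}(-\Delta_B(t)),
\]
where $I$ runs over the sets of good blocks. Fix an integer $M>32N$. The sets with $|I|>M$ contribute at most $(\varepsilon\mathcal W)^{M+1}e^{\varepsilon\mathcal W}=O(T^{-N}\mathcal W)$. In the other terms replace $\Delta_B$ by $P_B$. The error is at most $\eta\mathcal We^{\varepsilon\mathcal W}$, and the result belongs to $\B_{JM}$.

In both cases the product lies in $\B+\tO(T^{-N}\min(W(f_\tau),T))$, with $J$ and $M$ deterministic. We take expectations and use \eqref{gain}.
\end{proof}

\begin{Lemma}\label{outer}
$\mathbf N(\A,N)$ implies $\mathbf F(\A,N)$.
\end{Lemma}

We need the following elementary fact, proved in the Appendix.

\begin{Lemma}\label{integral}
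Let $\nu$ be measurable and locally bounded on $[0,\infty)$, with $\nu(s)=P(s)+\tO(s^{-3/2-N})$ for some $P\in\A$ and $N\ge0$. Let $n\ge1$ be an integer and $R=T^{3/4}$. Then
\[
\int_0^{t-h-R}\nu(s)(t-h-s)^{-1/2-n}ds\in\A+\tO(T^{-3/2-N}R^{1/2-n}).
\]
\end{Lemma}

\begin{proof}[Proof of Lemma \ref{outer}]
Applied to constant profiles, the hypothesis gives $V_h(t,y)\in\A+\tO(T^{-N})$ for all $y\le3L$. Consider the normalized source
\begin{equation}\label{Sigma}
\Sigma(t,\cdot)=e^{-\gamma\mu_t}\sigma_t(\mu_t+\cdot)=V_0(t,\cdot)-p_1*V_1(t,\cdot).
\end{equation}
By \eqref{vbound}, it lies in $\A+\tO(T^{-N})$ uniformly on $[-2L,2L]$. Outside this interval it is negligible in $E_K$, by Lemma \ref{heat}. So Lemma \ref{glue} gives, for each $K$, an element $P$ of $\A$ with coefficients in $E_K$ such that
\begin{equation}\label{source}
\|\sigma_s(\mu_s+\cdot)-P(s)\|_{E_K}=\tO(s^{-3/2-N}),\qquad s\to\infty .
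\end{equation}
Fix an integer $M\ge4N+8$, and take $K=2M+2$. Let $2L\le y\le CT^{1/4}$. Apply \eqref{refl} at time $t-h$ with $z_0=\mu_t$, and split the integral according to $r=t-h-s$.

\emph{The range $1\le r\le R$.} By \eqref{kernel}, the remainder in \eqref{source} contributes $\tO(T^{-3/2-N})$. What is left is
\[
\int_1^R\!\!\int P(t-h-r)(x)\,H_r(y,x+\mu_{t-h-r}-\mu_t)\,dx\,dr .
\]
The increment $\mu_{t-h-r}-\mu_t$ is $\tO(T^{-1/4})$, and each derivative of $H_r$ is bounded for $r\ge1$. Expand $H_r$ in this increment to a high order, then use \eqref{shift} for $P$ and $\mu$. This shows that the integral lies in $\A+O(T^{-N'})$ for every $N'$.

\emph{The range $r\ge R$.} By Taylor's formula,
\[
H_r(y,x)=\sum_{n=1}^Mc_n\big[(y-x)^{2n}-(y+x)^{2n}\big]r^{-1/2-n}+O\big(T^{-M/4}(1+|x|)^K\big).
\]
The last term contributes $\tO(T^{-M/4})$. The others give a linear combination of the terms
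\[
y^i\mu_t^{i'}\int_0^{t-h-R}\nu(s)(t-h-s)^{-1/2-n}ds,\qquad i\le2n-1,
\]
where $\nu(s)=\int x^{i''}\sigma_s(x)dx$ with $i''\le K$. By \eqref{source}, Lemma \ref{integral} applies to $\nu$. Since $y^{2n-1}R^{1/2-n}\le C$, each term lies in $\A+\tO(T^{-3/2-N})$.

Thus $v_{t-h}(\mu_t+y)\in\A+\tO(T^{-3/2-N})$. It remains to multiply by $e^{-\gamma\mu_t}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(i)]
By Lemmas \ref{inner} and \ref{outer} and induction, $\mathbf N(\A,N)$ and $\mathbf F(\A,N)$ hold for every $N$. Next, for either algebra, $\mathbf N(\B,N)$ implies
\begin{equation}\label{unif}
q_{t-h}(f-\mu_t)\in\B+\tO(T^{1/32-N})\qquad\text{for all }f\in\C_T .
\end{equation}
Indeed the probability is negligible if $D(f)>3L$. If $D(f)\le3L$ and $W(f)\ge T^{1/32}$, it equals $1-\ngl$ by Lemma \ref{heavy}. The remaining case is covered by $\mathbf N(\B,N)$.
\end{proof}

\section{Proof of Proposition \ref{key}(ii)}

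\subsection{The first corrections are translations}

Fix $h$. Part (i) for constant profiles and Lemma \ref{glue} give an expansion to all orders
\[
V_h(t,y)\sim\sum_{j,b}\phi^h_{j,b}(y)\,t^{-j/2}(\log t)^b .
\]
Its coefficients and remainders are bounded by multiples of $e^{\gamma y}$, locally uniformly in $h$. By \eqref{const}, $V_h(t,y)$ converges to a limit $\phi_{0,0}(y)$ that does not depend on $h$ or $\mu$. All other terms therefore have $j\ge1$. By the proof of Lemma \ref{outer}, $\Sigma(t,\cdot)$ has an expansion to all orders in each $E_K$. By \eqref{Sigma}, its coefficients are $\sigma_{j,b}=\phi^0_{j,b}-p_1*\phi^1_{j,b}$.

Call $(j,b)$ \emph{exceptional} if $j=1$, or if $j=2$ and $b\ge1$. We have
\[
V_h(t,y)=e^{-\gamma\epsilon}V_0(t-h,y+\epsilon),\qquad \epsilon=\mu_t-\mu_{t-h}=-\frac{3h}{2\gamma t}+\tO(t^{-3/2}).
\]
So the integral of $V_h(t,\cdot)-V_0(t,\cdot)$ against a smooth compactly supported function has the form $c'/t+\tO(t^{-3/2})$. Hence the exceptional coefficients do not depend on $h$, up to null sets. We denote them by $\phi_{j,b}$.

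Let $(j,b)$ be exceptional or $(0,0)$, and put $\psi_{j,b}=\int_1^2p_r*\phi_{j,b}\,dr$. This is the coefficient of index $(j,b)$ in the expansion of
\begin{equation}\label{wtilde}
e^{-\gamma\mu_t}w_{t-h}(\mu_t+y)=\int_1^2\big(p_r*V_{h+r}(t,\cdot)\big)(y)\,dr .
\end{equation}
It satisfies $\frac12\psi_{j,b}''=(p_2-p_1)*\phi_{j,b}=-p_1*\sigma_{j,b}$, and it tends to $0$ at $-\infty$. Integrating twice,
\begin{equation}\label{slope}
\psi_{j,b}(y)=-2y_+\int\sigma_{j,b}+O(1).
\end{equation}
By Lemma \ref{tails}, $\phi_{0,0}(y)\ge cy_+$, so $c_0=\int\sigma_{0,0}$ is not zero.

Using the centring $a_t$, we can now write
\[
\int\sigma_t=c_0\,t^{-3/2}\exp\Big(\frac{P_1(\log t)}{\sqrt t}+\frac{P_2(\log t)+c_1}t+\tO(t^{-3/2})\Big),
\]
where $P_1$ and $P_2$ are polynomials and $P_2(0)=0$. For the rest of the section we take
\[
\gamma\mu_t=-\frac32\log t+\frac{P_1(\log t)}{\sqrt t}+\frac{P_2(\log t)}t .
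\]
Then $\int\Sigma(t,\cdot)=c_0(1+c_1/t)+\tO(t^{-3/2})$. Thus the exceptional $\sigma_{j,b}$ have integral zero. By \eqref{slope}, the exceptional $\psi_{j,b}$ are bounded.

\begin{Lemma}\label{outer2}
For this centring and $0<N\le2$, $\mathbf N(\A',N)$ implies $\mathbf F(\A',N)$.
\end{Lemma}

\begin{proof}
By the hypothesis and Lemma \ref{glue} at fixed $y$, the exceptional $\phi_{j,b}$ with $j/2<N$ vanish. So do the corresponding $\psi_{j,b}$.

Fix $T$ and $y,h\le CT^{1/4}$ with $y\ge2L$. By $\mathbf N(\A,2)$ and $\mathbf F(\A,2)$, the function \eqref{wtilde} lies in $\A+\tO((T')^{-2})$ on $[T',4T']$ for every $T'\ge T$. The constants do not depend on $(T,y,h)$. By Lemma \ref{glue}, this function equals $P(t)+\tO(t^{-2})$ for all $t\ge T$, with a single $P\in\A_J$.

Letting $t\to\infty$ identifies the terms of $P$ with $j\le2$. In particular, the terms of $P$ outside $\A'$ are exactly the exceptional terms $\psi_{j,b}(y)t^{-j/2}(\log t)^b$. Those that do not vanish have $j/2\ge N$ and bounded coefficients, so they are $\tO(T^{-N})$. Finally, by Lemma \ref{heat}, \eqref{wtilde} differs from $V_h(t,y)$ by a negligible amount on $[T,4T]$.
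\end{proof}

Lemmas \ref{inner} and \ref{outer2} give $\mathbf N(\A',2)$ by induction. By \eqref{unif}, this proves Proposition \ref{key}(ii) with $\mu$ in place of $m$. It also shows that all exceptional $\phi_{j,b}$ and $\sigma_{j,b}$ vanish. It remains to prove that $\mu=m$.

\subsection{The constants}

We follow the method of \cite{BBD2}. Let $\kappa>0$ be small, $\lambda=d\kappa^2$ and $\Lambda=\log(1/\lambda)$. Put $\hat\sigma_s=\int e^{-\gamma\kappa z}\sigma_s(z)dz$. By \eqref{duh},
\[
\int e^{-\gamma\kappa z}w_t(z)\,dz=\int_0^{t-1}e^{\lambda(t-s)}\hat\sigma_s\,ds .
\]
By \eqref{vbound}, the left side is bounded in $t$. This gives the exact identity
\begin{equation}\label{magic}
\int_0^\infty e^{-\lambda s}\hat\sigma_s\,ds=0 .
\end{equation}
Write $\equiv$ for equality, as $\kappa\downarrow0$, up to a polynomial in $\kappa$ and $o(\kappa^3)$. Let
\[
\cL[\rho]=\int_1^\infty\rho(s)s^{3\kappa/2}e^{-\lambda s}ds .
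\]
We use two facts.

(a) If $\rho(s)=\tO(s^{-3})$, then $\cL[\rho]\equiv0$. Indeed $e^{-\lambda s}=1-\lambda s+O((\lambda s)^{7/4})$, and the first two terms give analytic functions of $\kappa$. The same holds if $\rho$ depends analytically on $\kappa$, with a uniform bound.

(b) If $P$ is a polynomial, then $\cL[s^{-5/2}P(\log s)]\equiv\lambda^{3/2}\tilde P(\Lambda)$, where
\[
\tilde P(\Lambda)=\int_0^\infty x^{-5/2}P(\Lambda+\log x)(e^{-x}-1+x)\,dx .
\]
To see this, subtract $1-\lambda s$ from $e^{-\lambda s}$ and put $x=\lambda s$. The polynomial $\tilde P$ has the degree of $P$, and its leading coefficient is that of $P$ times $\Gamma(-\frac32)=\frac43\sqrt\pi$. In particular $\cL[s^{-5/2}]\equiv0$.

The times $s\le1$ contribute an analytic function of $\kappa$ to \eqref{magic}. For $s\ge1$,
\[
\hat\sigma_s=e^{(1-\kappa)\gamma\mu_s}\int e^{-\gamma\kappa y}\Sigma(s,y)\,dy .
\]
We have $|\Sigma(s,y)|\le Ce^{\gamma y}$, and $\Sigma(s,\cdot)$ is bounded in $E_4$. So we may expand $e^{-\gamma\kappa y}$ to third order, with an error $O(\kappa^4)$ in the last integral. Since the exceptional $\sigma_{j,b}$ vanish, that integral equals
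\[
\Pi_0(\kappa)+\frac{\Pi_1(\kappa)}s+\sum_{i\le3}\kappa^i\rho_i(s)+O(\kappa^4).
\]
Here $\Pi_0$ and $\Pi_1$ are polynomials, $\Pi_0(0)=c_0\neq0$, and $\rho_i(s)=\tO(s^{-3/2})$. Insert this in \eqref{magic}, expand $e^{(1-\kappa)\gamma\mu_s}$, use (a) and (b), and divide by $\Pi_0$. With $P_3=P_2+\frac12P_1^2$ we obtain
\begin{equation}\label{balance}
\cL[s^{-3/2}]+(1-\kappa)\cL[s^{-2}P_1(\log s)]+d^{3/2}\kappa^3\tilde P_3(\Lambda)\equiv0 .
\end{equation}

Recall that $\int_1^\infty s^{a-1}e^{-\lambda s}ds=\Gamma(a)\lambda^{-a}-\sum_{n\ge0}\frac{(-\lambda)^n}{n!(n+a)}$ for $a\notin-\mathbb Z_{\ge0}$. Take $a=-\frac12+\frac32\kappa$ and $a=-1+\frac32\kappa$. With $\Psi=\Gamma'/\Gamma$, this gives
\begin{align*}
\cL[s^{-3/2}]&\equiv-\sqrt{\pi d}\,\Big(3\kappa^2\Lambda+\tfrac94\kappa^3\Lambda^2+\tfrac92\Psi(-\tfrac12)\kappa^3\Lambda\Big),\\
\cL[s^{-2}]&\equiv-d\,\Big(\kappa^2\Lambda+\tfrac34\kappa^3\Lambda^2+\tfrac32\Psi(2)\kappa^3\Lambda\Big).
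\end{align*}
If $P_1\ne0$, then $\cL[s^{-2}P_1(\log s)]$ is an analytic function of $\kappa$ minus $(1+o(1))\lambda\int_0^\Lambda P_1$. This is seen by subtracting $1$ from $e^{-\lambda s}$ and splitting the integral at $s=1/\lambda$. The terms of order $\kappa^2$ in \eqref{balance} therefore force $P_1$ to be the constant $-3\sqrt{\pi/d}$.

With this value the terms $\kappa^2\Lambda$ and $\kappa^3\Lambda^2$ cancel between the first two members of \eqref{balance}. Since $\Psi(2)-\Psi(-\frac12)=2\log2-1$, what remains is
\[
-\tfrac32\sqrt{\pi d}\,(5-6\log2)\,\kappa^3\Lambda+d^{3/2}\kappa^3\tilde P_3(\Lambda)\equiv0 .
\]
By (b), $P_3$ has degree one and leading coefficient $\frac9{8d}(5-6\log2)$. As $P_2(0)=0$, we conclude that $\mu$ is the centring \eqref{mt}. This completes the proof of Proposition \ref{key}. \hfill$\Box$

\appendix
\section{Two lemmas on expansions}

\begin{proof}[Proof of Lemma \ref{glue}]
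Let $T_n=2^nT_0$, and let $P_n$ be the approximant on $[T_n,4T_n]$. On $[2T_n,4T_n]$ we have $\|P_{n+1}-P_n\|\le CT_n^{-N}(\log T_n)^K$. After rescaling, equivalence of norms on $\B_J$ shows that the coefficient of index $(j,b)$ in $P_{n+1}-P_n$ has norm at most $CT_n^{j/2-N}(\log T_n)^{K+J}$.

For $j/2<N$ the coefficients of $P_n$ thus converge, and we give $P$ their limits. For $j/2\ge N$ we give $P$ the coefficients of $P_0$. In both cases, the coefficient of index $(j,b)$ in $P-P_n$ has norm at most $CT_n^{j/2-N}(\log T_n)^{K+J+1}$. This proves the bound on $[T_n,2T_n]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{integral}]
By \eqref{shift}, it suffices to approximate the integral by an element of $\A$ in the variable $t'=t-h\in[T/2,4T]$. Write $\nu=P\mathbf 1_{s\ge1}+\rho$.

The contribution of $\rho$ from $s\ge t'/2$ is $\tO(T^{-3/2-N}R^{1/2-n})$. For $s\le t'/2$, expand $(1-s/t')^{-1/2-n}$, keeping the powers $s^i$ with $i<N+\frac12$. For these powers $s^i\rho(s)$ is integrable, and we extend the integrals to infinity. This gives an element of $\A$, with an error $\tO(T^{-1-n-N})$, which is small enough.

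A monomial of $P$ contributes
\[
(t')^{1/2-n-j/2}\int_{1/t'}^{1-R/t'}x^{-j/2}(\log t'+\log x)^b(1-x)^{-1/2-n}dx .
\]
Split this integral at $\frac12$. Expand the smooth factors to a high order, in powers of $x$ on the left and of $1-x$ on the right. The integrals of the remainders can be extended to $0$ and to $1$, at a cost smaller than any prescribed power of $T$. They are then polynomials in $\log t'$. The other terms integrate to constants, to terms $(t')^{i/2}(\log t')^{b'}$, and to terms $(R/t')^{i+1/2}$, with $i\in\mathbb Z$, each multiplied by a power of $\log t'$. As $R$ does not depend on $t'$, all of these belong to $\A$.
\end{proof}

\end{document}
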